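\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\tors}{\mathrm{tors}}

\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dlog}{dlog}
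\DeclareMathOperator{\Spec}{Spec}

\title[The $p$-adic regulator on $K_2$ of elliptic curves]{Surjectivity of the $p$-adic regulator on $K_2$ of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that the $p$-adic regulator on $K_2$ is surjective for every elliptic curve over every finite extension of $\Q_p$. As a consequence, $K_1$ of such a curve has finite torsion, which we compute, and the kernel of the Bloch--Saito reciprocity map is uniquely divisible. The proof rests on a functional independence property of the regulators of symbols supported on the multiples of a variable point.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$ with absolute Galois group $G_K$, and let $C$ be a smooth, projective, geometrically connected curve over $K$. Write $K_2^T(C)$ and $SK_1(C)$ for the kernel and cokernel of the tame symbol
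\[
  \partial\colon K_2(K(C)) \to \bigoplus_{x \in C} K(x)^\times,
\]
so that $K_1(C) = K^\times \oplus SK_1(C)$. The class field theory of Bloch \cite{Bl81} and Saito \cite{Sa85} provides a reciprocity map
\[
  \sigma\colon SK_1(C) \to \pi_1^{\ab}(C),
\]
and shows that $\ker \sigma$ is divisible and that $\pi_1^{\ab}(C)_{\tors}$ is finite. It leaves open whether $\ker \sigma$ is \emph{uniquely} divisible, or equivalently whether $SK_1(C)_{\tors}$ is finite. This is the analogue for curves of Tate's conjecture on the torsion of $K_2(K)$, proved by Merkurjev \cite{Me83}. Asakura and Saito \cite[Appendix]{AS07} showed that the answer is negative for some curves of higher genus. We show that it is always positive in genus one.

The question is governed by the regulator maps
\[
  \reg_\ell\colon K_2^T(C) \otimes \Q_\ell \to H^2(C, \Q_\ell(2)) = H^1(K, H^1(\bar{C}, \Q_\ell(2))),
\]
where $\bar{C} = C_{\bar{K}}$: the $\ell$-primary torsion of $SK_1(C)$ is finite exactly when $\reg_\ell$ is surjective. For $\ell \neq p$, finiteness was proved by Colliot-Th\'el\`ene and Raskind \cite{CTR85} for curves with good reduction, and by T.~Sato for Tate curves (see \cite{As06}). For recent work on prime-to-$p$ torsion in higher dimensions, see \cite{GKR26}.

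The case $\ell = p$ is harder. For an elliptic curve the target of $\reg_p$ has dimension at least $2[K : \Q_p]$, so one has to produce many elements of $K_2$ and prove that their regulators are independent. Asakura \cite{As06} did this for Tate curves when $K$ lies in a cyclotomic extension of $\Q_p$. For CM curves and for curves over $\Q$, the regulators of certain special elements are values of $p$-adic $L$-functions \cite{CdS88,BD14}, but these values are not known to be nonzero in general. Our main result has no hypothesis on the prime, the field, or the curve.

\begin{theorem}
  \label{thm:main}
  Let $E$ be an elliptic curve over a finite extension $K$ of $\Q_p$. Then
  \[
    \reg_\ell\colon K_2^T(E) \otimes \Q_\ell \to H^1(K, H^1(\bar{E}, \Q_\ell(2)))
  \]
  is surjective for every prime $\ell$, including $\ell = p$.
\end{theorem}

(Only the case $\ell = p$ is new. There the target equals its Bloch--Kato subspace $H_g^1$, so the theorem proves the local form of the Bloch--Kato conjecture \cite[Conj.~1.0.1]{As11} for $K_2$ of elliptic curves. We do not need $E$ to be defined over a number field.)

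\begin{corollary}
  \label{cor:main}
  Suppose that $C$ has genus one, or more generally that its Jacobian is isogenous over $\bar{K}$ to a product of elliptic curves. Then $\ker \sigma$ is uniquely divisible, and $\sigma$ induces an isomorphism of finite groups $SK_1(C)_{\tors} \cong \pi_1^{\ab}(C)_{\tors}$. In particular, for an elliptic curve $E/K$ with full Tate module $TE$,
  \[
    K_1(E)_{\tors} \cong \mu(K)^{\oplus 2} \oplus \bigl((TE)_{G_K}\bigr)_{\tors}.
  \]
\end{corollary}
\begin{proof}
  Over a finite extension $L/K$, there are maps from $C_L$ to elliptic curves $E_i$ inducing an isomorphism $\bigoplus_i H^1(\bar{E}_i, \Q_\ell) \cong H^1(\bar{C}, \Q_\ell)$. By Theorem \ref{thm:main}, $\reg_\ell$ is surjective for $C_L$. The regulator takes the norm to corestriction, which is surjective with $\Q_\ell$-coefficients, so $\reg_\ell$ is surjective for $C$.

  Suslin \cite{Su85} constructed exact sequences
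  \[
    0 \to K_2^T(C)/\ell^r \to H^2(C, \Z/\ell^r(2)) \to SK_1(C)[\ell^r] \to 0.
  \]
  Taking the direct limit and using the surjectivity of $\reg_\ell$, we identify $SK_1(C)[\ell^\infty]$ with the cokernel of $H^2(C, \Q_\ell(2)) \to H^2(C, \Q_\ell/\Z_\ell(2))$, which is $H^3(C, \Z_\ell(2))_{\tors}$. By Poincar\'e and Tate duality, $H^3(C, \Z_\ell(2))$ is the pro-$\ell$ part of $\pi_1^{\ab}(C)$. Thus $SK_1(C)_{\tors}$ is finite, of the same order as $\pi_1^{\ab}(C)_{\tors}$. The torsion subgroup of $\ker \sigma$ is then finite and divisible, hence zero, and the first two assertions follow. For the last, use $\pi_1^{\ab}(E) \cong G_K^{\ab} \oplus (TE)_{G_K}$.
\end{proof}

To prove Theorem \ref{thm:main}, we use symbols supported on the multiples of a variable point $P \in E(K)$. An integral combination of them, with coefficients $n_k$, gives an element of $K_2^T(E)$ as soon as a single equation $\prod_k w_k(P)^{n_k} = 1$ holds, where the $w_k$ are explicit rational functions on $E$. The argument then has two steps:
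\begin{enumerate}
  \item At a suitable point $P$, solve this equation with \emph{$p$-adic} exponents and with a prescribed regulator. This needs an independence statement for the regulators as functions of $P$, which we prove over $\CC$ by monodromy.
  \item Approximate the exponents by integers, and move $P$ slightly so that the equation holds again.
\end{enumerate}

Elements of $K_2$ supported on non-torsion points were studied by Goncharov--Levin \cite{GL98} and Rolshausen--Schappacher \cite{RS98}. In step (1), we pass from $p$-adic to complex functions through their common differential equation, as in Lawrence--Venkatesh \cite[\S3]{LV20} and, for unipotent connections, Hast \cite[\S3]{Ha21}. We treat the embeddings of $K$ as independent variables, as in Chabauty's method over number fields \cite{Si13}. Step (2) is a $p$-adic counterpart of Green's argument for the density of Noether--Lefschetz loci \cite[\S5]{CHM88}.

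The paper is laid out as follows. In \S\ref{section:symbols}, we construct the symbols. In \S\ref{section:periods}, we express their regulators as solutions of algebraic differential equations. In \S\ref{section:independence}, we prove the independence statement. In \S\ref{section:surjectivity}, we carry out the approximation and prove Theorem \ref{thm:main}. We end with some questions in \S\ref{section:future}.

\section{Symbols supported on multiples of a point}
\label{section:symbols}
In this section, we construct a sequence of symbols depending on a point of $E$, and we say when a combination of them gives an element of $K_2^T(E)$. Our convention for the tame symbol is $\partial_x\{f, g\} = (-1)^{ab} (f^b/g^a)(x)$, where $a = \ord_x f$ and $b = \ord_x g$.

Fix a Weierstrass equation $y^2 = x^3 + Ax + B$ for $E$, with origin $O$. For $k \geq 1$, let $S_k \subset E$ be the complement of the points of order at most $k$. We write points of $E \times S_k$ as $(Q, P)$, and we denote the section $Q = jP$ by $[jP]$. Let $\lambda(P)$ be the slope of the tangent line at $P$, and put
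\[
  f(Q) = \frac{x(Q) - x(2P)}{y(Q) - y(P) - \lambda(P)(x(Q) - x(P))}, \qquad f_i(Q) = f(Q - iP).
\]
The divisor of $f_i$ on $E \times S_2$ is $[iP] - 2[(i + 1)P] + [(i + 2)P]$. The divisors of $f_0, \dots, f_{k - 2}$ define the first map in a split exact sequence
\begin{equation}
  \label{eqn:lattice}
  0 \to \Z^{k - 1} \to \bigoplus_{j = 0}^{k} \Z\,[jP] \to \Z^2 \to 0,
\end{equation}
whose second map sends $\sum a_j [jP]$ to $(\sum a_j, \sum j a_j)$.

The sections $[O], [P], \dots, [kP]$ are disjoint over $S_k$. Let $\pi_k\colon W_k \to S_k$ be their complement in $E \times S_k$, and set
\[
  H = H^1(\bar{E}, \Q_p(2)) = (V_p E)(1), \qquad \MM = R^1 \pi_{1*} \Q_p(2).
\]
Thus $\MM$ is a local system of rank $3$ on $S_1 = E \setminus \{O\}$, with stalks $M_P = H^1(\bar{E} \setminus \{O, P\}, \Q_p(2))$. The residue along $[P]$ gives an exact sequence
\begin{equation}
  \label{eqn:M}
  0 \to H \to \MM \xrightarrow{\res} \Q_p(1) \to 0.
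\end{equation}
Since $H^0(K, \Q_p(1)) = 0$, we may regard $H^1(K, H)$ as a subspace of $H^1(K, M_P)$ for every $P \in S_1(K)$.

The units $f_0, \dots, f_{k - 2}$ on $W_k$ have Kummer classes $(f_i)$. By \eqref{eqn:lattice} and the Gysin sequence, over $S_k$ we have
\[
  R^1 \pi_{k*} \Q_p(2) = \MM \oplus \bigoplus_{i = 0}^{k - 2} \Q_p(1) \cdot (f_i).
\]
Let $\pr$ be the projection onto $\MM$. It is compatible with increasing $k$, and it satisfies $\res \circ \pr = \sum_j j \res_{[jP]}$, as one checks on each summand.

Let $k \geq 5$. The symbol $\{f_0, f_{k - 2}\}$ has a class $(f_0) \cup (f_{k - 2}) \in H^2(W_k, \Q_p(2))$. The fibres of $\pi_k$ are affine curves, so the Leray spectral sequence, followed by $\pr$, sends it to a class
\[
  \kappa_k \in H^1(S_k, \MM).
\]
Residues in \'etale cohomology agree with tame symbols, for a suitable choice of sign in \eqref{eqn:M}. Hence $\res(\kappa_k)$ is the Kummer class of the unit
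\[
  w_k = \prod_{j = 0}^{k} \bigl(\partial_{[jP]} \{f_0, f_{k - 2}\}\bigr)^j \in \OO(S_k)^\times.
\]

\begin{lemma}
  \label{lemma:order}
  The function $w_k$ vanishes to order $k$ at every point $T$ of exact order $k$.
\end{lemma}
\begin{proof}
  The divisors of $f_0$ and $f_{k - 2}$ are disjoint over $S_k$, so
  \[
    w_k(P) = f(kP)^k \cdot \frac{f((k - 2)P)^{k - 2} \, f((3 - k)P)^2}{f((k - 1)P)^{2(k - 1)} \, f((4 - k)P)^2}.
  \]
  Since $k \geq 5$, none of $-2T, -T, 3T, 4T$ lies in $\{O, T, 2T\}$, so the fraction is a unit at $P = T$. Multiplication by $k$ is \'etale, so $f(kP)$ has a simple zero there.
\end{proof}

Fix $m \geq 5$ and let $I = \{5, \dots, m\}$. For a vector $n = (n_k)_{k \in I}$, we write $\kappa_n = \sum_k n_k \kappa_k$, and we use the same convention for the other additive objects indexed by $k$ below.

\begin{lemma}
  \label{lemma:correction}
  Let $P \in S_m(K)$ and $n \in \Z^I$, and suppose that $\prod_k w_k(P)^{n_k} = 1$. Then there is $\xi \in K_2^T(E)$ with $\reg_p(\xi) = \kappa_n(P)$ in $H^1(K, M_P)$.
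\end{lemma}
\begin{proof}
  Restrict the $f_i$ to the fibre over $P$, and let $t_j \in K^\times$ be the tame symbol of $\xi' = \sum_k n_k \{f_0, f_{k - 2}\}$ at $jP$, for $0 \leq j \leq m$. All other tame symbols of $\xi'$ are trivial. We have $\prod t_j = 1$ by Weil reciprocity and $\prod t_j^j = 1$ by hypothesis. Tensoring \eqref{eqn:lattice} for $k = m$ with $K^\times$, we find $c_0, \dots, c_{m - 2} \in K^\times$ such that $\sum_i \{c_i, f_i\}$ has the same tame symbols as $\xi'$. Take $\xi = \xi' - \sum_i \{c_i, f_i\}$. The class of $\{c_i, f_i\}$ lies in $H^1(K, \Q_p(1) \cdot (f_i))$, so it is killed by $\pr$.
\end{proof}

\section{Regulators as \texorpdfstring{$p$}{p}-adic periods}
\label{section:periods}
In this section, we describe how $\kappa_k(P)$ varies with $P$. Here and in \S\ref{section:independence}, we assume that $E$ has good or split multiplicative reduction. Let $v$ be the normalized valuation of $K$, and fix the branch of the $p$-adic logarithm with $\log p = 0$.

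\subsection{Coordinates on Galois cohomology}
\label{subsection:coordinates}
We use the standard facts in \cite[\S3]{BK90} and \cite[\S1]{Ne93}, including Hyodo's theorem that a de Rham extension of semistable representations is semistable (see also \cite[\S6]{Be02}).

Let $M$ be one of $H$, $M_P$, $\Q_p(1)$. Then $M$ is semistable and $F^0 D_{\dR}(M) = 0$. The slopes of $\varphi$ on $D_{\st}(M)$ lie in $[-2, -1]$, so $\varphi - 1$ is bijective. The quotient $H^1(K, M)/H_g^1(K, M)$ is dual to $H_e^1(K, M^\vee(1))$, which vanishes because it is a quotient of $(F^0 D_{\dR}(M))^\vee$. Thus every extension
\[
  0 \to M \to L \to \Q_p \to 0
\]
is de Rham, and therefore semistable.

The element $1$ has a unique lift $e_F \in F^0 D_{\dR}(L)$ and a unique lift $e_\varphi \in D_{\st}(L)^{\varphi = 1}$. If $b \in H^1(K, M)$ is the class of $L$, we set
\[
  \nu(b) = N e_\varphi \in D_{\st}(M)^{\varphi = 1/p}, \qquad y(b) = e_F - e_\varphi \in D_{\dR}(M).
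\]
The map $(\nu, y)$ is $\Q_p$-linear and functorial in $M$. It is injective, because its vanishing at $b$ splits the filtered $(\varphi, N)$-module $D_{\st}(L)$. The kernel of $\nu$ is $H_f^1(K, M)$. For $M = \Q_p(1)$, we identify $D_{\dR}(M)$ with $K$ so that $y$ sends the Kummer class of $w \in K^\times$ to $\log w$.

\subsection{Variation in families}
We need three results on $p$-adic local systems $\LL$ on a smooth connected variety $S/K$. All our local systems admit $\Z_p$-lattices.
\begin{enumerate}
  \item[(A)] (Liu--Zhu \cite{LZ17}) If the stalk of $\LL$ at one closed point is de Rham, then $\LL$ is de Rham. In that case, the fibre of the associated filtered connection at any closed point is Fontaine's $D_{\dR}$ of the stalk.
  \item[(B)] (Diao--Lan--Liu--Zhu \cite[Thm.~1.1]{DLLZ23}) For de Rham $\LL$, this filtered connection comes functorially from an algebraic one $\Dc(\LL)$ with regular singularities, and $H^i(\bar{S}, \LL) \otimes B_{\dR} \cong H_{\dR}^i(S, \Dc(\LL)) \otimes B_{\dR}$.
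  \item[(C)] (Shimizu \cite{Sh22}) A de Rham local system becomes horizontal semistable on a small polydisc $U$ around any given point of $S(K)$, after a finite extension $K'/K$. In particular, there is a $(\varphi, N)$-module $D$ and a horizontal isomorphism $D \otimes \OO \cong \Dc(\LL)$ over $U_{K'}$ which, at every $P \in U(K')$, identifies $D$ with the $(\varphi, N)$-module $D_{\st}(\LL_P|_{G_{K'}})$.
\end{enumerate}

By (A), the local system $\MM$ is de Rham. Let $\Mc = \Dc(\MM)$. From \eqref{eqn:M}, we get an exact sequence of algebraic connections on $S_1$
\[
  0 \to D_{\dR}(H) \otimes \OO \to \Mc \xrightarrow{\res} \OO \to 0,
\]
whose outer terms are trivial.

\begin{lemma}
  \label{lemma:monodromy}
  Fix an embedding $K \hookrightarrow \CC$, and let $V$ be a fibre of $\Mc_\CC$. A monodromy-stable subspace $V' \subseteq V$ on which $\res$ is nonzero is equal to $V$.
\end{lemma}
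\begin{proof}
  Moving $P$ along a loop $\gamma$ changes a class $a \in H_1(E(\CC) \setminus \{O, P\})$ by $\pm (a \cdot \gamma)$ times a small circle around $P$. The invariant classes are therefore the multiples of this circle, and $H^0(\bar{S}_1, \MM^\vee)$ has dimension one. By (B) and regularity, every monodromy-invariant linear form on $V$ is a multiple of $\res$. Now $V/V'$ is a quotient of $\ker(\res)$, so it has trivial monodromy. Any linear form on $V/V'$ is thus a multiple of $\res$ that vanishes on $V'$, and so it is zero.
\end{proof}

\begin{lemma}
  \label{lemma:periods}
  Let $P_0 \in S_m(K)$. There are a disc $U \subset S_m^{\mathrm{an}}$ around $P_0$, algebraic forms $\theta_k \in \Gamma(S_k, \Mc \otimes \Omega^1)$, and analytic sections $\nu_k, y_k$ of $\Mc$ over $U$, for $k \in I$, such that:
  \begin{enumerate}
    \item $\nu(\kappa_k(P)) = \nu_k(P)$ and $y(\kappa_k(P)) = y_k(P)$ for all $P \in U(K)$;
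    \item $\nabla \nu_k = 0$ and $\nabla y_k = \theta_k$;
    \item $\res \theta_k = \dlog w_k$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Let $\LL_k$ be the extension of $\Q_p$ by $\MM$ on $S_k$ with class $\kappa_k$. It is de Rham by \S\ref{subsection:coordinates} and (A). Looking at fibres, we see that $F^0 \Dc(\LL_k) \to \OO$ is an isomorphism. So the vectors $e_F$ form an algebraic section of $\Dc(\LL_k)$ over all of $S_k$, and we put $\theta_k = \nabla e_F$.

  Apply (C) to $\LL_k$ at $P_0$, and let $e \in D$ correspond to $e_\varphi$ at $P_0$. Then $e$ and $Ne$ define horizontal sections, which are defined over $K$ because their values at $P_0$ are. The image of $e$ in $\OO$ is constant, hence equal to $1$, and $\varphi e = e$. The $\varphi$-invariant lift of $1$ remains unique over $K'$, so $e(P) = e_\varphi$ at every $P \in U(K)$. Thus $\nu_k = Ne$ and $y_k = e_F - e$ satisfy (1) and (2).

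  Finally, $\res(\kappa_k)$ is the Kummer class of $w_k$, so $\res y_k = \log w_k$ on $U(K)$. Differentiating gives (3) near $P_0$, and hence on $S_k$.
\end{proof}

\section{Functional independence}
\label{section:independence}
In this section, we show that the values of the $y_k$ at a suitable point span a fibre of $\Mc$ over $\Q_p$, with one derivative to spare. We first prove an independence statement over $\CC$ and then transfer it to $K$.

Keep the notation of Lemma \ref{lemma:periods}. Let $\omega$ be a nonzero invariant differential on $E$, and define sections of $\Mc \oplus \OO$ near $P_0$ by
\[
  Y_k = \Bigl(y_k, \frac{\dlog w_k}{\omega}\Bigr).
\]
Choose an algebraic local parameter $z$ at $P_0$ and, shrinking $U$, a horizontal frame of $\Mc$ over $U$. Then each $Y_k$ is a vector in $K[[z]]^4$.

For an embedding $\tau\colon K \hookrightarrow \CC$, let $Y_k^\tau \in \CC[[z]]^4$ be obtained by applying $\tau$ to the coefficients. The frame and $y_k$ are formal solutions of linear algebraic differential equations with no singularities on $S_k$. Therefore $Y_k^\tau$ converges near $z = 0$ and defines a holomorphic section of $\Mc_\CC \oplus \OO$, which continues analytically along every path in $S_k(\CC)$.

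\begin{lemma}
  \label{lemma:complex}
  Let $A \subseteq \CC^I$ be a subspace of dimension at least $4$. Then there are arbitrarily small $z \in \CC$ for which the map $A \to \CC^4$, $n \mapsto Y_n^\tau(z)$, is surjective.
\end{lemma}
\begin{proof}
  By Gaussian elimination, $A$ contains vectors $n^{(1)}, \dots, n^{(4)}$ whose last nonzero entries equal $1$ and occur at indices $k_1 < \dots < k_4$. Put $Z_j = Y_{n^{(j)}}^\tau$. We show by induction on $j \leq 4$ that $Z_1 \wedge \dots \wedge Z_j$ is not identically zero; the case $j = 4$ gives the lemma.

  By Lemma \ref{lemma:order}, the last coordinate of $Z_1$ is a rational function with a pole at each point of order $k_1$. In particular it is nonzero, which settles $j = 1$.

  Now let $2 \leq j \leq 4$, and suppose that $\Omega = Z_1 \wedge \dots \wedge Z_{j - 1}$ is nonzero but $\Omega \wedge Z_j = 0$. Write $k = k_j$, and choose a point $T$ of exact order $k$ and a small circle around it. For a path $\delta$ in $S_k(\CC)$ from $P_0$ to this circle, consider the loop that follows $\delta$, goes once around the circle, and returns along $\delta$. This loop is null-homotopic in $S_{k - 1}(\CC)$, so continuation along it fixes $\Omega$. It changes $Z_j$ into $Z_j + (u_\delta, 0)$, where $u_\delta$ is a horizontal section of $\Mc_\CC$ near $P_0$. Hence
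  \begin{equation}
    \label{eqn:wedge}
    \Omega \wedge (u_\delta, 0) = 0.
  \end{equation}

  Explicitly, $u_\delta$ is obtained by integrating $\theta_{n^{(j)}}$ around the circle in a horizontal frame at $T$, and transporting the result back along $\delta$. Preceding $\delta$ by a loop therefore changes $u_\delta$ by the monodromy of that loop. Since $\pi_1(S_k(\CC))$ surjects onto $\pi_1(S_1(\CC))$, the span of the $u_\delta$ is monodromy-stable. By Lemmas \ref{lemma:order} and \ref{lemma:periods}(3), we have $\res u_\delta = 2 \pi i k \neq 0$. By Lemma \ref{lemma:monodromy}, the $u_\delta$ span all horizontal sections.

  It follows from \eqref{eqn:wedge} that, at a general point near $P_0$, the span of $Z_1, \dots, Z_{j - 1}$ contains the three-dimensional fibre of $\Mc_\CC \oplus 0$. It also contains $Z_1$, whose last coordinate is nonzero. This is impossible, as $j - 1 \leq 3$.
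\end{proof}

\begin{proposition}
  \label{prop:span}
  Let $d = [K : \Q_p]$ and $m = 4d + 7$, and let $A_0 = \{n \in \Q_p^I : \nu_n = 0\}$. There is a point $P \in U(K)$ such that the $\Q_p$-linear map $A_0 \to K^4$, $n \mapsto Y_n(P)$, is surjective.
\end{proposition}
\begin{proof}
  The horizontal section $\nu_n$ is determined by its value at $P_0$. This value lies in $D_{\st}(M_{P_0})^{\varphi = 1/p}$, which has dimension at most $3$ over $\Q_p$. So $\dim A_0 \geq |I| - 3 = 4d$.

  Fix an isomorphism $\bar{\Q}_p \cong \CC$, and let $\tau_1, \dots, \tau_d$ be the $\Q_p$-embeddings of $K$ in $\bar{\Q}_p$. Starting from $A^{(0)} = A_0 \otimes_{\Q_p} \CC$, we choose small complex numbers $z_1, \dots, z_d$ in turn so that $n \mapsto Y_n^{\tau_i}(z_i)$ maps $A^{(i - 1)}$ onto $\CC^4$, and we let $A^{(i)}$ be the kernel of this map. Lemma \ref{lemma:complex} allows this, since $\dim A^{(i - 1)} \geq 4d - 4(i - 1) \geq 4$. The resulting map $A^{(0)} \to (\CC^4)^d$ is surjective. Consequently there are $n^{(1)}, \dots, n^{(4d)} \in A_0$ such that the $4d \times 4d$ determinant
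  \[
    \Delta(z_1, \dots, z_d) = \det \bigl( Y_{n^{(j)}}^{\tau_i}(z_i) \bigr)_{i, j}
  \]
  is nonzero as a formal power series.

  This series also converges $p$-adically near the origin. In coordinates given by a $\Q_p$-basis of $K$, the substitution $z_i = \tau_i(z)$ is an invertible linear change of variables. A nonzero convergent power series cannot vanish on a neighbourhood of $0$ in $\Q_p^d$. Hence $\Delta(\tau_1 z, \dots, \tau_d z) \neq 0$ for some arbitrarily small $z \in K$. At the corresponding point $P$, the vectors $Y_{n^{(j)}}(P)$ form a $\Q_p$-basis of $K^4$.
\end{proof}

\section{Surjectivity of the regulator}
\label{section:surjectivity}
In this section, we prove Theorem \ref{thm:main}. The main point is the following.

\begin{proposition}
  \label{prop:finite-part}
  If $E$ has good or split multiplicative reduction, then the image of $\reg_p$ contains $H_f^1(K, H)$.
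\end{proposition}

For Tate curves, one more class is needed.

\begin{lemma}
  \label{lemma:tate}
  Let $E$ be a Tate curve and $\ell$ any prime. There is a $G_K$-equivariant map $H^1(\bar{E}, \Q_\ell(2)) \to \Q_\ell(1)$ for which the composite
  \[
    K_2^T(E) \xrightarrow{\reg_\ell} H^1(K, H^1(\bar{E}, \Q_\ell(2))) \to H^1(K, \Q_\ell(1)) \xrightarrow{v} \Q_\ell
  \]
  is nonzero.
\end{lemma}

We first deduce the theorem from these two statements.

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Using the norm as in the proof of Corollary \ref{cor:main}, we may enlarge $K$. So assume that $E$ has good reduction or is a Tate curve, and put $\epsilon = 0$ or $\epsilon = 1$ respectively.

  For $\ell \neq p$, we have $H^0(K, (V_\ell E)(1)) = 0$. By the Euler characteristic formula and local duality, the target of $\reg_\ell$ then has dimension $\dim (V_\ell E)_{G_K} = \epsilon$. If $\epsilon = 1$, Lemma \ref{lemma:tate} gives a nonzero class in the image.

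  For $\ell = p$, the map $\nu$ embeds $H^1(K, H)/H_f^1(K, H)$ in $D_{\st}(V_p E)^{\varphi = 1}$, which also has dimension $\epsilon$. The image of $\reg_p$ contains $H_f^1(K, H)$ by Proposition \ref{prop:finite-part}. If $\epsilon = 1$, it is strictly larger by Lemma \ref{lemma:tate}, because $v$ vanishes on $H_f^1(K, \Q_p(1))$.
\end{proof}

\subsection{The finite part}
We prove Proposition \ref{prop:finite-part}. Take $m = 4d + 7$, any $P_0 \in S_m(K)$, and $P$ as in Proposition \ref{prop:span}. Let $b \in H_f^1(K, H)$. By that proposition, there is $n \in \Q_p^I$ with
\begin{equation}
  \label{eqn:choice}
  \nu_n = 0, \qquad y_n(P) = y(b), \qquad \sum_k n_k \frac{\dlog w_k}{\omega}(P) \neq 0.
\end{equation}
Multiplying $b$ and $n$ by a power of $p$, we may assume that $n \in \Z_p^I$. Since $(\nu, y)$ is injective, $\kappa_n(P) = b$ in $H^1(K, M_P)$. In particular $\res(\kappa_n(P)) = 0$, which means that
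\begin{equation}
  \label{eqn:relation}
  \sum_k n_k \, v(w_k(P)) = 0, \qquad \sum_k n_k \log w_k(P) = 0.
\end{equation}

The first equation in \eqref{eqn:relation} has integer coefficients, so its solutions in $\Z^I$ are dense among its solutions in $\Z_p^I$. Choose integer solutions $n^{(j)}$ converging to $n$. By \eqref{eqn:choice} and \eqref{eqn:relation}, the $K$-analytic function $\sum_k n_k \log w_k$ has a simple zero at $P$. By the implicit function theorem, for large $j$ there are points $P_j \in U(K)$, converging to $P$, with
\[
  \sum_k n_k^{(j)} \log w_k(P_j) = 0.
\]
For large $j$, we also have $v(w_k(P_j)) = v(w_k(P))$ for all $k \in I$. Then $\prod_k w_k(P_j)^{n_k^{(j)}}$ is a unit of $K$ with logarithm zero, so it is a root of unity.

Let $h = |\mu(K)|$. By Lemma \ref{lemma:correction}, there are $\xi_j \in K_2^T(E)$ with $\reg_p(\xi_j) = h \kappa_{n^{(j)}}(P_j)$. We compute their coordinates in the horizontal frame of $\Mc$, in which $D_{\dR}(H)$ is a constant subspace. By Lemma \ref{lemma:periods},
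\[
  (\nu, y)(\reg_p \xi_j) = h \cdot \bigl(\nu_{n^{(j)}}(P_j), y_{n^{(j)}}(P_j)\bigr) \longrightarrow h \cdot (0, y(b)) = (\nu, y)(hb).
\]
As $(\nu, y)$ is an injective linear map between finite-dimensional $\Q_p$-vector spaces, $\reg_p(\xi_j)$ converges to $hb$. The image of $\reg_p$ is a $\Q_p$-subspace, hence closed, so it contains $b$.
\qed

\begin{remark}
  The points $P_j$ are zeros of nonconstant rational functions defined over the field $F \subseteq K$ generated by the coefficients of the Weierstrass equation. So the $\xi_j$ are defined over finite extensions of $F$ inside $K$. If $F$ is a number field, they are global classes.
\end{remark}

\subsection{Tate curves}
Lemma \ref{lemma:tate} goes back to T.~Sato and Asakura (see \cite{As06}). We include a short proof using symbols of the same kind as theirs.

Let $q$ be the Tate parameter. Choose $r$ with $\ell^r \nmid 2v(q)$, and let $t = q^a$ with $a$ large and prime to $\ell$. The assertion is invariant under isogeny, so we may assume that $E = \mathbb{G}_m/t^{6\Z}$. Let $T$ be the class of $t^2$, a point of order $3$. Let $g_1$ and $g_2$ be the functions with divisors $3(T) - 3(O)$ and $3(2T) - 3(O)$, normalized by $g_1(2T) = g_2(T) = 1$. The tame symbols of $\xi = \{g_1, g_2\}$ are trivial at $T$ and $2T$, and also at $O$ by Weil reciprocity. So $\xi \in K_2^T(E)$.

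Put $\vartheta(u) = \prod_{i \geq 0} (1 - t^{6i} u) \prod_{i \geq 1} (1 - t^{6i}/u)$. Then
\[
  g_1 = c \, u^{-1} \frac{\vartheta(u/t^2)^3}{\vartheta(u)^3}, \qquad g_2 = c' u^{-2} \frac{\vartheta(u/t^4)^3}{\vartheta(u)^3},
\]
and the normalizations give $v(c) = 4v(t)$ and $v(c') = 10v(t)$. Let $R = K\langle s, s^{-1} \rangle$. The substitution $u = t^3 s$ defines a map $\Spec R \to E$, under which
\[
  g_1 = c_1 s^{-1} (1 + t h_1), \qquad g_2 = c_2 s (1 + t h_2),
\]
with $h_1, h_2 \in \OO_K\langle s, s^{-1} \rangle$ and $v(c_1) = v(c_2) = v(t)$. For $a$ large, $1 + t h_1$ and $1 + t h_2$ are $\ell^r$-th powers in $R$. The class of $\xi$ in $H^2(R, \Z/\ell^r(2))$ is therefore
\begin{equation}
  \label{eqn:annulus}
  (c_1) \cup (c_2) + (-c_1 c_2) \cup (s).
\end{equation}

Let $\bar{R} = R \otimes_K \bar{K}$. This ring has trivial Picard group, so $H^1(\bar{R}, \Z/\ell^i(1)) = \bar{R}^\times/\ell^i$ for all $i$. The degree of the dominant monomial is a Galois-invariant homomorphism $\bar{R}^\times \to \Z$. Composing it with restriction from $\bar{E}$ and twisting, we obtain a $G_K$-equivariant map $H^1(\bar{E}, \Z_\ell(2)) \to \Z_\ell(1)$. By \eqref{eqn:annulus}, the image of $\xi$ in $H^1(K, \Z_\ell(1))$ has valuation congruent to $\pm 2v(t) = \pm 2a\,v(q)$ modulo $\ell^r$. This is nonzero, which proves Lemma \ref{lemma:tate}.
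\qed

\section{Future directions}
\label{section:future}
The proof uses genus one in an essential way. The functions $w_k$ keep acquiring new zeros because the torsion points of $E$ give infinitely many divisors, and the same construction on a simple abelian variety of higher dimension has no such supply. By \cite{AS07}, Theorem \ref{thm:main} does not extend to all curves. It is conjectured to hold for curves defined over number fields \cite{As11}, and a proof would have to use the field of definition.

Another problem is to make the construction effective. The number of symbols needed for the finite part is $4[K : \Q_p] + 3$, but we have no bound on the precision required in the approximation. A lower bound for the determinant $\Delta$ at an explicit point would be a first step towards computing topological generators of $K_2^T(E)$ modulo its $p$-divisible elements.

\end{document}
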